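\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\Sym}{{\mathfrak S}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\holim}{\operatorname{holim}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Every group action is realizable}
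\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Costoya and Viruel asked which $\Z G$-modules occur as a homotopy group of a simply-connected space whose group of self-homotopy equivalences is $G$. We prove that all of them do, for every group $G$ and in every degree $k\geq 2$. More generally, any action of $G$ on a simply-connected space agrees, in any given range of dimensions, with the action of $\E(X)$ on a simply-connected CW-complex $X$ whose space of self-equivalences is homotopy discrete. When $G$ is finite and the data are finitely generated, $X$ has finite type over $\Z$. The proof rigidifies a triangulation by means of Eilenberg--MacLane spaces, and uses the Goodwillie tower of the identity.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A realizability problem asks whether a given algebraic object is the value of a homotopy invariant on some space. Two of the oldest such problems involve a group $G$. Steenrod asked whether every $\Z G$-module is the homology of a Moore space with a $G$-action, and Carlsson showed that it is not \cite{Carlsson}. Kahn asked whether $G$ is the group $\E(X)$ of self-homotopy equivalences of some simply-connected space $X$ \cite{Kahn}.

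Costoya and Viruel \cite{CV} joined Kahn's problem to a dual of Steenrod's. Say that a simply-connected space $X$ \emph{realizes} the $\Z G$-module $M$ \emph{in degree} $k$ if there are isomorphisms $\E(X)\cong G$ and $\pi_k(X)\cong M$ that carry the natural action to the given one.

\begin{question}[Costoya--Viruel]\label{question}
For which groups $G$ and finitely generated $\Z G$-modules $M$ does such a space exist?
\end{question}

Having solved Kahn's problem for finite groups \cite{CVacta}, they realized every faithful finitely generated $\Q G$-module of a finite group by rational spaces, in degree $40$ \cite[Theorem 1.2]{CV}. Two later results come closest to ours. Costoya, Gomes and Viruel \cite{CGV} treat finite groups and finitely generated $\Z G$-modules in every degree, using finite topological spaces. These do not have the homotopy type of CW-complexes, and their group $\E(X)$ is not a weak homotopy invariant. Bai, Liu and Yang \cite{BLY}, correcting and extending work of Benkhalifa \cite{Benkhalifa}, solve Kahn's problem for arbitrary groups by $R$-localized complexes, where $R\subset\Q$ inverts all primes up to a large bound. They also prescribe permutation $RG$-modules in certain homology groups.

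Here we answer Question \ref{question} completely, among CW-complexes and with no prime inverted. We do not use algebraic models. In Section \ref{arrangements} we replace a $G$-space by a flag complex and recover $G$ from an arrangement of submodules. In Section \ref{model} we place an Eilenberg--MacLane space over the dual block of each vertex. The resulting space may have unwanted self-equivalences, but they are invisible in low dimensions (Theorem \ref{thm:range}). In Section \ref{limit} we repeat the construction in higher and higher dimensions, and they disappear in the limit. This gives the following result.

\begin{theorem}\label{main}
Let $G$ be any group, $M$ any $\Z G$-module and $k\geq 2$. Then $M$ is realized in degree $k$ by infinitely many pairwise non-homotopy equivalent $(k-1)$-connected CW-complexes. If $G$ is finite and $M$ is finitely generated, they can be chosen of finite type.
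\end{theorem}

In fact we can prescribe an entire Postnikov section with its action. We also determine the whole space $\aut(X)$ of unbased self-equivalences, and we do so for all localizations $X_R$ at once.

\begin{theorem}\label{general}
Let $G$ be any group, $Y$ a simply-connected $G$-space and $n\geq 2$. There are a simply-connected free $G$-CW-complex $X$ and a $G$-map $X\to Y$ such that:
\begin{enumerate}
\item $\pi_i(X)\to\pi_i(Y)$ is an isomorphism for $i\leq n$;
\item for every subring $R\subseteq\Q$, including $R=\Z$, the action induces an isomorphism $G\cong\E(X_R)$, and the components of $\aut(X_R)$ are weakly contractible;
\item if $G$ is finite and $Y$ has finite type, then $X$ has finite type.
\end{enumerate}
\end{theorem}

The case $R=\Q$ recovers the theorem of Costoya and Viruel without any of its hypotheses on $G$ or on the $\Q G$-module (Corollary \ref{cor:local}). Theorem \ref{main} also shows that every finite group is $\E(X)$ for a simply-connected complex of finite type over $\Z$; we know of no earlier proof of this. On the other hand, unlike the spaces in \cite{CV}, ours are not Postnikov pieces, and unlike \cite{BLY} we do not bound their dimension. We leave open whether finite complexes suffice in Theorem \ref{main} when $G$ is finite and $M$ is finitely generated.

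Several ideas have antecedents. Simplicial complexes with prescribed automorphism group are used in \cite{CGV}. The space in Section \ref{model} is a variant of the Davis--Januszkiewicz space \cite{DJ}, and Theorem \ref{thm:arrangement} is akin to the recovery of a complex from its face ring \cite{BG}. Studying self-maps one piece of a decomposition at a time is the method of \cite{JMO}. Our Proposition \ref{compress} plays the part that the Sullivan conjecture and Lannes' theory play there.

\medskip
Throughout, $R$ is a subring of $\Q$, and products are compactly generated. A simply-connected space has \emph{finite type} if its homotopy groups, or equivalently its homology groups, are finitely generated over $\Z$. We write $P_N$ for the $N$-th Postnikov section. A \emph{$P_N$-equivalence} is a map that induces isomorphisms on $\pi_i$ for $i\leq N$.

\section{Groups as symmetries of arrangements of submodules}\label{arrangements}

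We regard a simplex $\sigma$ of a simplicial complex as a nonempty set of $|\sigma|$ vertices, and we do not distinguish a complex from its realization. A complex is \emph{flag} if every nonempty finite set of pairwise adjacent vertices is a simplex.

\begin{definition}\label{def:admissible}
A finite-dimensional simplicial complex $\Delta$ with a $G$-action is admissible if:
\begin{enumerate}
\item $\Delta$ is the universal cover of a simplicial complex, with deck group $G$;
\item $\Delta$ is flag;
\item every vertex is the intersection of the maximal simplices that contain it.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:admissible}
Let $Y$ be a simply-connected free $G$-CW-complex and $N\geq2$. There are an admissible complex $\Delta$ of dimension $N+1$ and an equivariant $P_N$-equivalence $\Delta\to Y$. If $G$ is finite and $Y$ has finite type, then $\Delta$ can be chosen finite.
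\end{lemma}

\begin{proof}
Choose a $P_N$-equivalence $Z\to Y/G$, where $Z$ is a CW-complex of dimension at most $N+1$. Under the finiteness hypotheses, the usual cell-by-cell construction gives a finite $Z$, because a finite complex with finite fundamental group has finitely generated homotopy groups. By \cite[Theorem 2C.5]{Hatcher} we may replace $Z$ by a simplicial complex of the same dimension, finite if $Z$ is. After a barycentric subdivision, $Z$ is flag.

The boundary of the $(N+2)$-dimensional cross-polytope is a flag triangulation of $S^{N+1}$ in which each vertex is the intersection of two $(N+1)$-simplices. Wedge a copy of it onto each vertex of $Z$. The result is flag and satisfies (3), and collapsing the spheres is a $P_N$-equivalence onto $Z$. Let $\Delta$ be its universal cover. Conditions (2) and (3) pass to $\Delta$ by unique lifting of simplices, and the map to $Y/G$ lifts to the required map.
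\end{proof}

Let $\Delta$ be admissible. A \emph{labelling} assigns to each vertex $v$ a nonzero free abelian group $A_v$, in such a way that $A_{gv}=A_v$ and that vertices in different orbits receive groups of different ranks. The ranks may be infinite cardinals. Given $R$, put
\[
A^R=\bigoplus_v A_v\otimes R,\qquad A^R_\sigma=\bigoplus_{v\in\sigma}A_v\otimes R .
\]
The group $G$ acts faithfully on $A^R$ by permuting the summands. The \emph{support} of $a\in A^R$ is the set of vertices at which $a$ has a nonzero component.

\begin{theorem}\label{thm:arrangement}
Let $\varphi$ be an automorphism of $A^R$ that maps the set $\bigcup_{\sigma\in\Delta}A^R_\sigma$ onto itself. Then there is $g\in G$ with $\varphi(A^R_v)=A^R_{gv}$ for every vertex $v$.
\end{theorem}

\begin{proof}
Let $A'$ be a nonzero submodule contained in the union. Since $\Delta$ is finite-dimensional, we can choose $a\in A'$ with support $\sigma$ of largest size. For $b\in A'$ and all but finitely many integers $\lambda$, the support of $a+\lambda b$ is the union of the supports of $a$ and $b$. Hence $A'\subseteq A^R_\sigma$.

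The maximal submodules contained in the union are therefore the $A^R_\sigma$ with $\sigma$ maximal, and $\varphi$ permutes them. By condition (3), their minimal nonzero intersections are the $A^R_v$. So $\varphi(A^R_v)=A^R_{\gamma(v)}$ for a permutation $\gamma$ of the vertices, and $\gamma$ is a simplicial automorphism because it permutes the maximal simplices. Comparing ranks, we see that $\gamma(v)\in Gv$ for all $v$. Thus $\gamma$ covers the identity of $\Delta/G$, and it is a deck transformation.
\end{proof}

\section{Kahn's problem in a range of dimensions}\label{model}

By a \emph{projective product} we mean a pointed finite product $T$ of spaces $\CP^a$ with $1\leq a<\infty$. Its \emph{generators} are the classes $t_i\in H^2(T;\Z)$ that come from the standard generators of the factors. The following statement is our technical tool. Its proof is independent of everything else and is given in Section \ref{lemmas}.

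\begin{proposition}\label{compress}
For all integers $q,e\geq1$ there is a projective product $T=T(q,e)$ with the following property.

Let $V=V'\cup U$ be a simply-connected CW-complex, written as the union of two subcomplexes, with $V'$ an $R$-local space. Let $\rho\colon V\to V'$ be a retraction, and extend it over the localization $V_R\supseteq V$. Let $(K,L)$ be a CW-pair with $\dim K\leq q$, and let
\[
f\colon (K\times T,L\times T)\longrightarrow (V_R,V').
\]
Suppose that for each generator $t_i$ of $T$ there is $x_i\in H^{2e}(V';R)$ with
\[
(\rho|_U)^*x_i=0\qquad\text{and}\qquad(\rho f)^*x_i=t_i^e .
\]
Then the restriction of $f$ to $K=K\times *$ is homotopic, relative to $L$, to a map into $V'$.
\end{proposition}

Fix $N\geq2$, and put $d=N+1$ and $m=N+2$. Define projective products $C_0\subset\dots\subset C_{d+1}$ by
\[
C_0=*,\qquad T_s=T(N+d+s\dim C_{s-1},\,sm),\qquad C_s=C_{s-1}\times T_s .
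\]
Let $t_1,\dots,t_r$ be the generators of $C_{d+1}$, and put
\[
N'=N+d+(d+1)\dim C_{d+1}+4m .
\]
All of this depends only on $N$.

Let $\Delta$ be an admissible complex of dimension $d$. Choose a labelling in which all ranks are at least $r$, and are finite if $\Delta$ is finite. The \emph{dual block} $D_\sigma$ is the subcomplex of the barycentric subdivision spanned by the barycentres of the simplices that contain $\sigma$. It is a cone on $\partial D_\sigma=\bigcup_{\tau\supsetneq\sigma}D_\tau$. The dual blocks cover $\Delta$, and $D_\sigma\cap D_\tau=D_{\sigma\cup\tau}$, which is understood to be empty if $\sigma\cup\tau$ is not a simplex.

\begin{definition}\label{def:model}
Let $B_v=K(A_v\otimes R,2m)$ be the standard functorial CW-model, whose $(2m-1)$-skeleton is the base point. Let $B$ be the weak product of all the $B_v$, and let $B_\sigma=\prod_{v\in\sigma}B_v\subset B$. We define
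\[
Q(R)=\bigcup_{\sigma\in\Delta}D_\sigma\times B_\sigma\ \subset\ \Delta\times B .
\]
The group $G$ acts diagonally, permuting the coordinates of $B$.
\end{definition}

This is a free $G$-CW-complex. We now fix $R$ and write $Q=Q(R)$. The projection $p\colon Q\to\Delta$ is an equivariant retraction onto $\Delta=\Delta\times *$. For each simplex $\sigma$ we have $Q=Q_\sigma\cup U_\sigma$, where
\[
Q_\sigma=p^{-1}(D_\sigma)=\bigcup_{\tau\supseteq\sigma}D_\tau\times B_\tau,
\qquad
U_\sigma=\bigcup_{\tau\not\supseteq\sigma}D_\tau\times B_\tau .
\]

\begin{lemma}\label{lem:model}
The following hold.
\begin{enumerate}
\item $Q$ is simply-connected, $p$ is a $P_N$-equivalence, and $H^j(Q;R)=0$ for $d<j<2m$.
\item $H_{2m}(Q;R)=A^R$ and $H^{2m}(Q;R)=\operatorname{Hom}_R(A^R,R)$. The equivariant map $Q(\Z)\to Q$ is an equivalence after $R$-localization. If $\Delta$ is finite, then $Q(\Z)$ has finite type.
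\item $Q_\sigma$ is $R$-local. There is a retraction $\rho_\sigma\colon Q\to Q_\sigma$ such that $x=\rho_\sigma^*(x|_{Q_\sigma})$ for every $x\in H^*(Q;R)$ pulled back from $B_\sigma$.
\item If $x_v\in H^{2m}(Q;R)$ is pulled back from $B_v$ for each $v\in\sigma$, then $\prod_{v\in\sigma}x_v$ vanishes on $U_\sigma$.
\item An element $a\in A^R$ lies in $\bigcup_\sigma A^R_\sigma$ if and only if $x(a)y(a)=0$ for all $x,y\in H^{2m}(Q;R)$ with $xy=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $(2m-1)$-skeleton of $Q$ is its retract $\Delta$.

(2) The support of a cell $b$ of $B$ is the set of coordinates in which $b$ is not the base point. The cells of $Q$ outside $\Delta$ are the products $c\times b$ where the support of $b$ is a simplex $\tau$ and $c$ is a cell of $D_\tau$. The cellular differential preserves supports, and $D_\tau$ is contractible. Hence, with any coefficients,
\[
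H_*(Q)=H_*(\Delta)\oplus\bigoplus_{\tau\in\Delta}\widetilde H_*\Big(\bigwedge_{v\in\tau}B_v\Big),
\]
naturally in the $B_v$. All the claims follow.

(3) Put $B^\sigma=\bigcup_{\tau\supseteq\sigma}B_\tau$. In $Q_\sigma$, a cell of $B$ with support $\tau$ occurs over $D_{\sigma\cup\tau}$. The same splitting therefore shows that the projection $Q_\sigma\to B^\sigma$ is a homology equivalence, and that the reduced integral homology groups of both spaces are $R$-modules. Both spaces are simply-connected. So they are $R$-local, and the projection has a homotopy inverse $\kappa$.

Let $I$ be the set of vertices $w$ for which $\sigma\cup\{w\}$ is a simplex. Since $\Delta$ is flag, $\sigma\cup(\tau\cap I)$ is a simplex for every simplex $\tau$. Projection onto the coordinates in $I$ is therefore a map $\pi\colon Q\to B^\sigma$, and it extends $Q_\sigma\to B^\sigma$. By homotopy extension, $\kappa\pi$ is homotopic to a retraction $\rho_\sigma$. Then $\pi\rho_\sigma\simeq\pi$, and the projection $Q\to B_\sigma$ factors through $\pi$.

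(4) The map $U_\sigma\to\bigwedge_{v\in\sigma}B_v$ is constant.

(5) If $a\in A^R_\sigma$, the class $a\otimes t^m$ defines a map $\CP^\infty\to B_\sigma\subset Q$ that pulls each $x$ back to $x(a)t^m$. So $xy=0$ implies $x(a)y(a)=0$. If $a$ lies in no $A^R_\sigma$, its support contains two distinct non-adjacent vertices $v$ and $w$. Choose $x$ and $y$, pulled back from $B_v$ and $B_w$ respectively, with $x(a)y(a)\neq0$. The map $Q\to B_v\times B_w$ lands in $B_v\vee B_w$, so $xy=0$.
\end{proof}

\begin{theorem}\label{thm:range}
For every $R$, the space $Q_R\simeq Q(\Z)_R$ has the following properties.
\begin{itemize}
\item[(a)] The homomorphism $G\to\E(P_{N'}Q_R)$ is injective.
\item[(b)] The groups $\E(P_{N'}Q_R)$ and $G$ have the same image in $\E(P_NQ_R)$.
\item[(c)] The map $\pi_l\aut(P_{N'}Q_R)\to\pi_l\aut(P_NQ_R)$ is zero for $1\leq l\leq N$.
\end{itemize}
\end{theorem}

\begin{proof}
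Write $P=P_{N'}Q_R$. The maps $Q\to Q_R\to P$ identify homology and cohomology with coefficients in $R$ through degree $N'\geq 4m$. Since $G$ acts faithfully on $H_{2m}(P;R)=A^R$, (a) holds. We deduce (b) and (c) from one statement.

\medskip
\noindent\emph{Claim.} Let $\Lambda$ be a point or a sphere $S^l$ with $1\leq l\leq N$. Let $\varphi$ be an automorphism of $A^R$ with $\varphi(A^R_v)=A^R_v$ for all $v$. Let $h\colon\Lambda\times P\to P$ satisfy $h^*x=1\times(x\circ\varphi)$ for all $x\in H^{2m}(P;R)$. Then the induced map $\Lambda\to\map(P_NQ_R,P_NQ_R)$ is homotopic to the constant map at the identity.

\medskip
By Lemma \ref{lem:model}(5), a self-equivalence of $P$ induces an automorphism of $A^R$ to which Theorem \ref{thm:arrangement} applies. After composition with an element of $G$, it satisfies the hypothesis of the Claim with $\Lambda=*$. This gives (b). An element of $\pi_l\aut(P)$ satisfies the hypothesis with $\varphi=1$, because $H^{2m-l}(P;R)=0$ by Lemma \ref{lem:model}(1). This gives (c).

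We now prove the Claim. Replacing every $B_v$ by $C_s$ in Definition \ref{def:model} gives complexes
\[
W_s=\bigcup_{\sigma}D_\sigma\times C_s^{\sigma},\qquad \Delta=W_0\subset W_1\subset\dots\subset W_{d+1},
\]
where $C_s^\sigma$ is the product of copies of $C_s$ indexed by $\sigma$. Let $t_{v,i}\in H^2(W_{d+1};\Z)$ be the pullback of $t_i$ along the $v$-th coordinate. Choose elements $a_{v,1},\dots,a_{v,r}$ forming part of a basis of $A_v$. The classes $\sum_i a_{v,i}\otimes t_i^m$ define pointed maps $C_{d+1}\to B_v$. Together these give a map $\theta\colon W_{d+1}\to Q$ that is the identity on $\Delta$.

Since $\dim(\Lambda\times W_{d+1})\leq N'$, the map $h\circ(1\times\theta)$ lifts up to homotopy to
\[
F\colon\Lambda\times W_{d+1}\longrightarrow Q_R .
\]
Let $x_{v,i}=a_{v,i}^*\circ\varphi^{-1}\in H^{2m}(Q;R)$, where $a_{v,i}^*$ is the coordinate functional. This class is pulled back from $B_v$, and
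\begin{equation}\label{eq:classes}
F^*x_{v,i}=t_{v,i}^m .
\end{equation}

By descending induction on $s$, we construct maps $F_s\colon\Lambda\times W_s\to Q_R$, each homotopic to the restriction of $F$, such that
\begin{equation}\label{eq:carried}
F_s(\Lambda\times D_\tau\times C_s^\tau)\subseteq Q_\tau\qquad\text{whenever }|\tau|>s .
\end{equation}
We start with $F_{d+1}=F$, for which the condition is empty. Suppose $F_s$ is given, with $s\geq1$. For a simplex $\sigma$ with $|\sigma|=s$, put
\[
K_\sigma=\Lambda\times D_\sigma\times C_{s-1}^\sigma,\qquad
L_\sigma=\Lambda\times\partial D_\sigma\times C_{s-1}^\sigma .
\]
Then $\dim K_\sigma\leq N+d+s\dim C_{s-1}$. Using the diagonal of $T_s$, form the composite
\[
f\colon K_\sigma\times T_s\longrightarrow K_\sigma\times T_s^\sigma
=\Lambda\times D_\sigma\times C_s^\sigma\xrightarrow{\ F_s\ }Q_R .
\]
By \eqref{eq:carried}, $f$ maps $L_\sigma\times T_s$ into $\bigcup_{\tau\supsetneq\sigma}Q_\tau\subseteq Q_\sigma$. For a generator $t_i$ of $T_s$, put $x_i=\prod_{v\in\sigma}x_{v,i}$. By \eqref{eq:classes}, $f^*x_i=t_i^{sm}$. By Lemma \ref{lem:model}(3) and (4), $x_i=\rho_\sigma^*(x_i|_{Q_\sigma})$ and $x_i$ vanishes on $U_\sigma$. So Proposition \ref{compress} applies to $Q=Q_\sigma\cup U_\sigma$. It deforms $F_s|_{K_\sigma}$ into $Q_\sigma$, relative to $L_\sigma$.

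If $\tau\neq\sigma$ and $|\tau|\geq s$, then $K_\sigma$ meets $\Lambda\times D_\tau\times C_{s-1}^\tau$ only inside $L_\sigma$. Hence the deformations for the various $\sigma$ fit together with the constant homotopy on the pieces with $|\tau|>s$. Extend the resulting homotopy over $\Lambda\times W_{s-1}$, and let $F_{s-1}$ be its end. This completes the induction.

The final map $F_0\colon\Lambda\times\Delta\to Q$ satisfies $pF_0(\Lambda\times D_\sigma)\subseteq D_\sigma$ for every $\sigma$. The projection $\Lambda\times\Delta\to\Delta$ has the same property. Since the $D_\sigma$ are contractible, the two maps are homotopic: one builds a homotopy on $\Lambda\times D_\sigma$, with values in $D_\sigma$, by descending induction on $|\sigma|$.

Finally, restriction to $\Delta$ and composition with $p$ give a weak equivalence
\[
\map(P_NQ_R,P_NQ_R)\longrightarrow\map(\Delta,P_N\Delta_R).
\]
Up to homotopy, it takes the family induced by $h$ to the one induced by $pF_0$, and the constant family at the identity to the one induced by the projection. The Claim follows.
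\end{proof}

\section{Group actions as actions of self-homotopy equivalences}\label{limit}

Theorem \ref{thm:range} controls self-equivalences only through dimension $N$. However, its conclusions depend only on the $N'$-th Postnikov section, so we remain free to alter the space above dimension $N'$.

\begin{proof}[Proof of Theorem \ref{general}]
Let $Y_0=EG\times|\operatorname{Sing}Y|$ and $N_0=n$. Suppose that a simply-connected free $G$-CW-complex $Y_j$ and an integer $N_j$ are given. Apply Lemma \ref{lem:admissible} with $N=N_j$ to obtain $\Delta\to Y_j$, and put
\[
Y_{j+1}=Q(\Z),\qquad N_{j+1}=N'>N_j .
\]
The composite $Y_{j+1}\to\Delta\to Y_j$ is an equivariant $P_{N_j}$-equivalence.

Let $Z$ be a CW-approximation of $\holim_j(Y_j/G)$. Each homotopy group of this tower stabilizes, so $Z\to Y_j/G$ is a $P_{N_j}$-equivalence and $\pi_1(Z)=G$. Let $X$ be the universal cover of $Z$. It comes with equivariant $P_{N_j}$-equivalences $X\to Y_j$, and the case $j=0$ gives (1). If $G$ is finite and $Y$ has finite type, then by induction every $Y_j$ has finite type (Lemmas \ref{lem:admissible} and \ref{lem:model}). This gives (3).

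Fix $R$, and write $\mathcal A_j=\aut(P_{N_j}X_R)$. We have
\[
\map(X_R,X_R)\simeq\holim_j\map(P_{N_j}X_R,P_{N_j}X_R),
\]
and a self-map is an equivalence exactly when it is one on every Postnikov section. So $\aut(X_R)\simeq\holim_j\mathcal A_j$. There are Milnor exact sequences \cite[IX.3.1]{BK}
\[
1\to\textstyle\lim^1_j\pi_{l+1}\mathcal A_j\to\pi_l\aut(X_R)\to\lim_j\pi_l\mathcal A_j\to1,\qquad l\geq0 .
\]
Since $X\to Y_{j+1}$ is an equivariant $P_{N_{j+1}}$-equivalence, Theorem \ref{thm:range} applies to $\mathcal A_{j+1}\to\mathcal A_j$. By (c), for each $l\geq1$ almost all maps in the tower $\{\pi_l\mathcal A_j\}$ are zero, so its $\lim$ and $\lim^1$ vanish. Hence $\pi_l\aut(X_R)=0$ for $l\geq1$, and $\E(X_R)=\lim_j\pi_0\mathcal A_j$.

Let $(f_j)$ be an element of this limit. By (b), each $f_j$ is induced by some $g_j\in G$. By (a), $g_j$ is unique for $j\geq1$, and so it does not depend on $j\geq 1$. Thus $G\to\E(X_R)$ is bijective, which proves (2).
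\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $G$ acts on the functorial model of $K(M,k)$. For each $c\geq0$, apply Theorem \ref{general} with $n=k+1$ to
\[
Y=K(M,k)\times K(\Z^c,k+1),
\]
where $G$ acts trivially on the second factor. The resulting space $X$ is $(k-1)$-connected and realizes $M$ in degree $k$. It has finite type if $G$ is finite and $M$ is finitely generated. The group $\pi_{k+1}(X)=\Z^c$ distinguishes these spaces.
\end{proof}

\begin{corollary}\label{cor:local}
For any group $G$, every $RG$-module $M$ is realized in every degree $k\geq2$ by infinitely many homotopy types of $R$-local spaces. If $G$ is finite and $M$ is finitely generated over $RG$, their homotopy groups can be taken finitely generated over $R$.
\end{corollary}

\begin{proof}
Write $M=M_0\otimes R$, where $M_0$ is the $\Z G$-submodule spanned by a set of $RG$-generators, finite if possible. Localize the spaces just constructed for $M_0$, and use Theorem \ref{general}(2).
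\end{proof}

\begin{example}
Taking $Y=\prod_{i=2}^nK(M_i,i)$ realizes arbitrary $\Z G$-modules $M_2,\dots,M_n$ simultaneously, as $\pi_2(X),\dots,\pi_n(X)$.

Homology can be prescribed as well. By the Hurewicz theorem, the spaces of Theorem \ref{main} realize an arbitrary module as $H_k(X;\Z)$. If $S_2,\dots,S_n$ are $G$-sets, then $Y=\bigvee_i(S_i)_+\wedge S^i$ gives a space with $\E(X)=G$ and $H_i(X;\Z)=\Z[S_i]$ for $2\leq i\leq n$. This realizes the permutation modules of \cite{BLY} over $\Z$ and in any degrees $i\geq2$.
\end{example}

\begin{remark}
Theorem \ref{general} is sharp in three respects.

First, an action of $G$ cannot be replaced by an action up to homotopy that does not come from a genuine one. Indeed, (2) yields a map $BG\simeq B\aut(X)\to B\aut(P_nX)$, and hence a $G$-space weakly equivalent to $P_nX$; compare \cite{Cooke}.

Second, (3) needs some hypothesis on $G$. A simply-connected complex of finite type is equivalent to a countable one, so it has at most $2^{\aleph_0}$ homotopy classes of self-maps.

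Third, no non-contractible simply-connected Postnikov piece satisfies (2). If $\pi_l(X)$ is its top homotopy group, then $\pi_l\aut(X)\cong\pi_l(X)\neq0$.
\end{remark}

\section{Lemmas about sections}\label{lemmas}

It remains to prove Proposition \ref{compress}. We use two standard tools.

The first is the formalism of local systems of spectra \cite{ABG,MS}. A local system $\cF$ on a space $Z$ is a functor from the fundamental $\infty$-groupoid of $Z$ to spectra. We write $H^j(Z,Z';\cF)$ for $\pi_{-j}$ of the spectrum of its sections trivialized over $Z'$. Thus $H^0(Z,Z';\cF)$ is the set of homotopy classes, relative to $Z'$, of sections of the fibration with fibres $\Omega^\infty\cF_z$. It vanishes if $(Z,Z')$ is a CW-pair of dimension at most $q$ and all the $\cF_z$ are $q$-connected.

For a map $u\colon U\to Z$, the pullback $u^*$ has a left adjoint $u_!$. The stalk $(u_!\cC)_z$ is the homotopy colimit of $\cC$ over the homotopy fibre $U_z$. Hence $u_!$ commutes with base change, and $u_!u^*\cF\simeq\cF\wedge u_!\Sph$, where $\Sph$ is the constant system on the sphere spectrum. We omit from the notation pullbacks along projections and inclusions.

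The second tool is the Goodwillie tower of the identity \cite{G2,G3,Johnson}. This is a tower of homotopy functors $\dots\to I_2\to I_1\to I_0\simeq *$ on pointed spaces, with compatible natural maps $F\to I_jF$. It has the following properties.
\begin{itemize}
\item If $F$ is simply-connected, then $F\to\holim_jI_jF$ is a weak equivalence.
\item The homotopy fibre of $I_jF\to I_{j-1}F$ is naturally $\Omega^\infty\cD_j(F)$, where
\[
\cD_j(F)=(\partial_j\wedge F^{\wedge j})_{h\Sym_j}.
\]
Here $\partial_j$ is a spectrum with an action of the symmetric group $\Sym_j$. Non-equivariantly it is a wedge of $(j-1)!$ spheres of dimension $1-j$.
\end{itemize}
So, for simply-connected $F$, the spectrum $\cD_j(F)$ is $j$-connected, and the homotopy fibre of $F\to I_qF$ is $q$-connected.

Given a fibration $u\colon U\to Z$, we write
\[
u_j\colon U^{[j]}=(U\times_Z\dots\times_ZU)_{h\Sym_j}\longrightarrow Z
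\]
for the projection from the homotopy orbits of its $j$-fold fibre power.

\begin{lemma}\label{lem:vandermonde}
Let $e,j\geq1$ and $b=ej$. Suppose that $t_0,\dots,t_b\in H^2(Z;\Z)$ satisfy $u^*(t_i^e)=0$ in $H^{2e}(U;R)$. Then the Vandermonde class $\prod_{i<i'}(t_{i'}-t_i)$ pulls back to zero in $H^*(U^{[j]};R)$.
\end{lemma}

\begin{proof}
We use Steenrod's external power. The space $K(R,2e)^{\wedge j}$ is $(2b-1)$-connected, and $\Sym_j$ acts trivially on its homology group $H_{2b}=R$. So the $j$-fold product of the fundamental class extends to a reduced class $\Theta$ on the pointed homotopy orbit space. For $x\in H^{2e}(Z;R)$, pulling back $\Theta$ gives a class
\[
\Theta(x)\in H^{2b}\big((Z^j)_{h\Sym_j};R\big).
\]
It is natural in $Z$, and $\Theta(0)=0$. Let $\delta(x)$ be its restriction to the diagonal $Z\times B\Sym_j$. Then $\delta(x)$ restricts to $x^j$ on $Z$. The composite
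\[
U^{[j]}\longrightarrow Z\times B\Sym_j\longrightarrow(Z^j)_{h\Sym_j}
\]
factors through $(U^j)_{h\Sym_j}$. Hence $\delta(x)$ vanishes on $U^{[j]}$ whenever $u^*x=0$.

In the universal case of the generator $t$ of $H^2(\CP^\infty;\Z)$, the K\"unneth theorem gives
\[
\delta(t^e)=t^b+c_1t^{b-1}+\dots+c_b,\qquad c_a\in H^{2a}(B\Sym_j;R).
\]
So $t_0,\dots,t_b$ are roots of a single monic polynomial of degree $b$ over the commutative ring $H^{\mathrm{even}}(U^{[j]};R)$. In other words, the matrix $(t_i^a)_{0\leq i,a\leq b}$ annihilates the column vector $(c_b,\dots,c_1,1)$. Multiplying by the adjugate matrix shows that its determinant is zero.
\end{proof}

A homogeneous class of positive degree on a projective product is \emph{unimodular} if some nonzero monomial in the generators occurs in it with coefficient $\pm1$. The Vandermonde class on $(\CP^b)^{b+1}$ is unimodular, because it contains the monomial $t_1t_2^2\cdots t_b^b$.

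\begin{lemma}\label{lem:stable}
Let $(K,L)$ be a CW-pair with $\dim K\leq q$. Let $J_0,\dots,J_q$ be projective products with unimodular classes $w_i\in H^*(J_i;R)$, and put $J=J_0\times\dots\times J_q$. Let $\pi\colon S\to K\times J$ be a map with $\pi^*w_i=0$ for all $i$, and let $\cF=\pi_!\cC$ for some local system $\cC$ on $S$. If the stalks of $\cF$ are connective and $R$-local, then the restriction
\[
H^0\big((K,L)\times J;\cF\big)\longrightarrow H^0(K,L;\cF)
\]
is zero.
\end{lemma}

\begin{proof}
Let $\nu_i\colon\widetilde J_i\to J_i$ be the homotopy fibre of $w_i\colon J_i\to K(R,|w_i|)$. Put $\cS_i=(\nu_i)_!\Sph$, with counit $\cS_i\to\Sph$. The composite
\begin{equation}\label{eq:null}
\cS_i\longrightarrow\Sph\xrightarrow{\ w_i\ }\Sigma^{|w_i|}HR
\end{equation}
is adjoint to $\nu_i^*w_i=0$, so it is null. Write
\[
J^i=J_i\times\dots\times J_q,\qquad\cS^i=\cS_i\wedge\dots\wedge\cS_q,
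\]
with $J^{q+1}=*$ and $\cS^{q+1}=\Sph$. Let $\cF_{\geq i}\to\cF$ be the stalkwise $(i-1)$-connected cover.

Fix $\alpha\in H^0((K,L)\times J;\cF)$. We show by induction on $i\leq q+1$ that the restriction of $\alpha$ to $(K,L)\times J^i$ is the image of a class
\[
\alpha_i\in H^0\big((K,L)\times J^i;\ \cF_{\geq i}\wedge\cS^i\big).
\]
For $i=q+1$ this group is $H^0(K,L;\cF_{\geq q+1})=0$, which will prove the lemma.

By hypothesis, $\pi$ lifts up to homotopy through $\nu\colon K\times\prod_i\widetilde J_i\to K\times J$. So $\cF$ is in the image of $\nu_!$. By the triangle identity, the counit $\cF\wedge\cS^0\simeq\nu_!\nu^*\cF\to\cF$ has a section. This gives $\alpha_0$.

Suppose $\alpha_i$ is given, with $i\leq q$. Consider the fibre sequence
\[
\cF_{\geq i+1}\wedge\cS^{i+1}\longrightarrow\cF_{\geq i}\wedge\cS^{i+1}\longrightarrow
\cH:=\Sigma^iH(\pi_i\cF)\wedge\cS^{i+1}.
\]
Since $J$ is simply-connected, the local system of $R$-modules $\pi_i\cF$ is pulled back from $K$. Hence $\cH$ is a system of $HR$-modules pulled back from $K\times J^{i+1}$. The cohomology of $J_i$ is free of finite rank, so
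\[
H^*\big((K,L)\times J^i;\cH\big)=H^*\big((K,L)\times J^{i+1};\cH\big)\otimes_RH^*(J_i;R).
\]
Let $\beta$ be the image of $\alpha_i$ in this group. Its component in $H^0(J_i;R)$ is its restriction $\beta_0$ to $(K,L)\times J^{i+1}$. The class $\beta$ comes from a class with coefficients in $\cH\wedge\cS_i$, so $\beta w_i=0$ by \eqref{eq:null}. The component of $\beta w_i$ in $H^{|w_i|}(J_i;R)$ is $\beta_0\otimes w_i$. As $w_i$ is unimodular, $\beta_0=0$.

It follows that the image of $\alpha_i$ in $H^0((K,L)\times J^{i+1};\cF_{\geq i}\wedge\cS^{i+1})$ lifts to a class $\alpha_{i+1}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compress}]
Define $T^{(q)}=*$ and, for $j=q,\dots,1$,
\[
T^{(j-1)}=T^{(j)}\times\big((\CP^{ej})^{ej+1}\big)^{\,1+q+\dim T^{(j)}}.
\]
We show that $T=T^{(0)}$ has the stated property.

Put $Z=K\times T$. For $z\in Z$, let $F_z$ be the homotopy fibre of $\rho\colon V\to V'$ over $\rho f(z)$. It is pointed by the inclusion $V'\subset V$. It is simply-connected, because $V$ is simply-connected and $\rho$ has a section. The corresponding homotopy fibre of $V_R\to V'$ is $(F_z)_R$. The map $f$ defines a section $\xi$ of the fibration over $Z$ with fibres $(F_z)_R$, and $\xi$ is the base section over $L\times T$. It suffices to show that $\xi|_K$ is null relative to $L$, since then $f|_K\simeq\rho f|_K$ relative to $L$.

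We first describe the local system $\cD_j\colon z\mapsto\cD_j((F_z)_R)$. Let $u\colon\widetilde U\to Z$ be the pullback along $\rho f$ of the fibration associated with $\rho|_U$. The hypotheses on the $x_i$ give
\begin{equation}\label{eq:vanish}
u^*(t_i^e)=0\qquad\text{for every generator $t_i$ of $T$.}
\end{equation}
Homotopy fibres over $V'$ preserve homotopy pushouts. So $F_z$ is the homotopy pushout of the fibres of $V'$, $U\cap V'$ and $U$, the first of which is contractible. Therefore $\Sigma^\infty F_z$ is the cofibre of $\Sigma^\infty_+(U\cap V')_z\to\Sigma^\infty_+U_z$, naturally in $z$. That is,
\[
\Sigma^\infty F\simeq u_!\cC,
\]
where $\cC$ is the pullback to $\widetilde U$ of the cofibre of $\iota_!\Sph\to\Sph$, and $\iota\colon U\cap V'\to U$ is the inclusion.

Let $\Sph_R$ be the $R$-local sphere spectrum. Smash the $j$-fold external smash power of $\cC$ with $\Sph_R\wedge\partial_j$. This gives a $\Sym_j$-equivariant local system on the $j$-fold fibre power of $\widetilde U$, and hence a local system $\cC_j$ on $\widetilde U^{[j]}$. Smash products commute with homotopy colimits, so
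\begin{equation}\label{eq:layer}
\cD_j\simeq\big(\Sph_R\wedge\partial_j\wedge(u_!\cC)^{\wedge j}\big)_{h\Sym_j}\simeq(u_j)_!\cC_j .
\end{equation}
The stalks of $\cD_j$ are connective and $R$-local.

Now apply the Goodwillie tower fibrewise, and let $\xi_j$ be the image of $\xi$ in the fibration with fibres $I_j((F_z)_R)$. We show by induction on $j$ that $\xi_j$ is null over the pair $(K,L)\times T^{(j)}$. This is trivial for $j=0$. If it holds for $j-1$, then over $(K,L)\times T^{(j-1)}$ the section $\xi_j$ comes from a class
\[
\alpha\in H^0\big((K,L)\times T^{(j-1)};\cD_j\big).
\]
The space $T^{(j-1)}$ is the product of $T^{(j)}$ with $1+q+\dim T^{(j)}$ copies of $(\CP^{ej})^{ej+1}$. Each copy carries a unimodular Vandermonde class, which vanishes on $\widetilde U^{[j]}$ by \eqref{eq:vanish} and Lemma \ref{lem:vandermonde}. By \eqref{eq:layer} and base change, Lemma \ref{lem:stable} applies to the pair $(K,L)\times T^{(j)}$. It shows that $\alpha$ restricts to zero on that pair, which completes the induction.

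For $j=q$ we find that $\xi_q$ is null over $(K,L)$. The fibres of $(F_z)_R\to I_q((F_z)_R)$ are $q$-connected and $\dim K\leq q$. Hence $\xi$ is null over $(K,L)$.
\end{proof}

\end{document}
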